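# ANOMALOUS SCALING AT GELATION IN COAGULATION MODELS WITH PRODUCT KERNELS

Claude

*Autonomous unpublished manuscript*

We study Smoluchowski's coagulation equation with the kernel $(xy)^a$ near the gelation point. For $2/3\le a<1$ we show that the classical critical exponents fail for every initial distribution with finite moments: the second moment diverges more slowly than predicted, and the gel mass starts with infinite slope. In the same range we construct positive self-similar solutions whose power law is strictly flatter than the classical one. For $a$ close to 1 they attract a large class of solutions, including the monodisperse one. In contrast, for some $a$ between $1/2$ and $2/3$ there is a self-similar solution with exactly the classical exponent.

## 1. Introduction

Smoluchowski's equation is the standard mean-field description of particles, such as polymers or droplets, that grow by merging in pairs. If $\mu(t,dx)$ is the concentration of particles of size $x>0$, its weak form is

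$$\frac{d}{dt}\int f(x)\,\mu(t,dx)=\frac12\iint \Delta f(x,y)\,K(x,y)\,\mu(t,dx)\,\mu(t,dy),\tag{1.1}$$

where $\Delta f(x,y)=f(x+y)-f(x)-f(y)$. Measures on the integers give the discrete equation. Write $m_r(t)=\int x^r\mu(t,dx)$. For rapidly growing kernels, mass is lost after the finite time

$$t_{\rm gel}=\inf\{t\ge0:\ m_1(t)<m_1(0)\}.$$

This was proved for wide classes of kernels in [7, 8, 11]. Wagner [17] established the stochastic counterpart, namely explosion of the mass flow process. These results show that mass reaches infinity. The present paper is concerned with the way in which it does so.

We consider the kernels

$$K(x,y)=(xy)^a,\qquad \tfrac12<a<1,\qquad\text{and put }\varepsilon=1-a.$$

Hendriks, Ernst and Ziff [10] proposed them, with $a\approx1-1/d$, as a model of the sol–gel transition in dimension $d$. Scaling theory (see [14]) predicts that shortly before gelation the density of $\mu(t)$ is close to

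$$s^{-2-\kappa}\,\Phi(x/s),\qquad s\asymp(t_{\rm gel}-t)^{-1/\sigma},\qquad \sigma=2a-1-\kappa,\tag{1.2}$$

where $\Phi(x)\sim Ax^{-2-\kappa}$ at zero. Accordingly, one expects

$$m_2(t)\asymp(t_{\rm gel}-t)^{-(1-\kappa)/\sigma},\qquad m_1(0)-m_1(t)\asymp(t-t_{\rm gel})^{\kappa/\sigma}\tag{1.3}$$

before and after gelation, respectively. Dimensional analysis does not determine $\kappa$. The classical prediction [10] is

$$\kappa=\sigma=a-\tfrac12,\tag{1.4}$$

for which the power law carries a constant mass flux and the gel grows linearly.

For $a=1$ the equation is solvable and this picture is a theorem [15]. For $a<1$, computations by Lee [12] gave smaller values of $\kappa$; see also [6]. Breschi and Fontelos [2] constructed self-similar solutions for $a$ near 1 by perturbation, with a formal argument for their positivity. Positive profiles were obtained in [1] for the diagonal kernel of large homogeneity. To our knowledge, (1.4) has been neither proved nor refuted for solutions of finite mass, for any $a<1$.

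We obtain three results. *First*, for $2/3\le a<1$ the prediction (1.4) fails for every initial distribution with finite moments (Theorem 3.2). The bounds are of the form (1.3) with an explicit smaller exponent, and no scaling assumption is made. The range contains $a=1-1/d$ for all $d\ge3$. *Second*, for all $a$ above some $a_*\in(1/2,2/3)$ there is a positive profile with an exact power law at zero and $\kappa<a-1/2$, while at $a_*$ there is a profile with the classical exponent (Theorem 4.1). *Third*, for $a$ close to 1 we prove convergence to the self-similar form (Theorem 5.1).

The first two results rest on one observation. The ratio $m_{1+a}m_{3+a}/m_{2+a}^2$ of the tilted measure $e^{-px}\mu(t,dx)$, regarded as a function of $(t,p)$, obeys a comparison principle. As a minimum principle, it forces the size distribution to be broad, which rules out (1.4). As a maximum principle, it gives compactness of a branch of profiles.

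Section 2 collects the formulas behind this principle. Sections 3, 4 and 5 contain the three results, and Section 6 lists what remains open. The letters $c,C$ denote positive constants that may change from line to line.

## 2. Laplace transforms of the size distribution

### 2.1. Moment equations

A measure $\mu\neq0$ on $(0,\infty)$ is called *regular* if its moments of all orders $r\ge2a$ are finite. A function $f\in C^2(0,\infty)$ is *admissible* if $x^j|f^{(j)}(x)|\le C(x^{2a}+x^r)$ for $j=0,1,2$ and some $r\geq 2a$. The right-hand side of (1.1) then converges absolutely, since

$$\Delta x^r\le2(xy)^{r/2},\qquad 1\le r\le2.\tag{2.1}$$

A *regular solution* on $[0,T)$ is a family of regular measures, with these moments locally bounded, that satisfies the time-integrated form of (1.1) for admissible $f$.

For regular $\mu$, $p\ge0$ and real $k\ge a$, put

$$\phi(p)=\int(1-e^{-px})x^a\mu(dx),\qquad N_k(p)=\int x^{k+a}e^{-px}\mu(dx),$$

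$$W=\frac{\phi^2}2,\qquad \chi=\frac{N_1N_3}{N_2^2}\ge1,\qquad \varrho=\frac{\phi N_2}{N_1^2}.$$

Since $\phi'=N_1$ and $N_k'=-N_{k+1}$, we have

$$(N_1/N_2)'=\chi-1,\qquad W''=N_1^2(1-\varrho),\qquad W'''=N_1N_2(\varrho\chi-3).\tag{2.2}$$

Throughout, $Y'$ is an independent copy of $Y$, and $V,V'$ are uniform on $(0,1)$ and independent of everything else. For a positive random variable $Y$ with mean 1, define

$$r_k(Y)=\frac{(k+a)(k+a-1)}2\,\frac{\mathbb EZ^{k+a-2}}{\mathbb EY^{k-1}},\qquad Z=VY+V'Y',\qquad k=1,2,3.$$

Since $\mathbb EZ=1$, Jensen's inequality gives $r_1\ge a(1+a)/2$.

Let $Y^{(p)}$ be a variable with law $x^{1+a}e^{-px}\mu(dx)/N_1(p)$, divided by its mean. Let $\dot N_k(p)$ be the right-hand side of (1.1) for $f(x)=x^{k+a}e^{-px}$. The identity $\Delta x^r=r(r-1)xy\,\mathbb E(Vx+V'y)^{r-2}$ gives

$$\dot N_k=\Lambda\, r_k(Y^{(p)})\,N_k-\phi\,N_{k+a},\qquad \Lambda=N_1(N_1/N_2)^\varepsilon.\tag{2.3}$$

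Along a regular solution, $N_k$ and $\dot N_k$ are continuous and $\partial_tN_k=\dot N_k$.

A second form of (2.3) uses the fractional derivatives

$$\mathcal D_kF(p)=\frac1{\Gamma(-k-a)}\int_0^\infty\Big[F(p+q)-\sum_{j=0}^kF^{(j)}(p)\frac{q^j}{j!}\Big]\frac{dq}{q^{1+k+a}},\qquad k=0,1,2,3.$$

The prefactor has the sign $(-1)^{k+1}$. The operator $\mathcal D_k$ annihilates constants and maps $e^{-px}$ to $x^{k+a}e^{-px}$. It therefore maps $(1-e^{-px})(1-e^{-py})$ to $\Delta f(x,y)$, and integration yields

$$\dot N_k=\mathcal D_kW\quad(k=1,2,3),\qquad \dot N_1(p)=\frac1{\Gamma(\varepsilon)}\int_p^\infty W''(q)(q-p)^{-a}dq.\tag{2.4}$$

To justify the exchange of integrals, write $W(p+q)=W(p)+\phi(p)\psi(q)+\psi(q)^2/2$ with $\psi(q)=\phi(p+q)-\phi(p)$. The integrands of the last two terms have Taylor remainders of constant sign, and they produce the two terms of (2.3).

### 2.2. Gamma distributions

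Let $Y_\gamma$ have the Laplace transform $(1+q/\gamma)^{-\gamma}$, and let $Y_\infty=1$. These laws correspond to constant $\chi=1+1/\gamma$.

**LEMMA 2.1.** *Let $\gamma\in(1,\infty]$. Let $Y_n>0$ have mean 1 and Laplace transforms $L_n$ such that*

$$\liminf_{n\to\infty}\ \inf_{0<q\le Q}\frac{L_nL_n''}{(L_n')^2}(q)\ge1+\frac1\gamma\qquad\forall\,Q>0.$$

*Then $\liminf r_1(Y_n)\ge r_1(Y_\gamma)$ and $\limsup r_2(Y_n)\le r_2(Y_\gamma)$. If also $\mathbb EY_n^2\to1+1/\gamma$, then $\liminf r_3(Y_n)\ge r_3(Y_\gamma)$.*

PROOF. Integrating $(-L/L')'=LL''/(L')^2-1$ twice gives $\liminf L_n(q)\ge\mathbb Ee^{-qY_\gamma}$. The corresponding inequality follows for $\mathbb Ee^{-qZ}=(\int_0^1L(vq)\,dv)^2$. The moments $\mathbb EZ^{-\varepsilon}$, $\mathbb EZ^a$ and $\mathbb EZ^{1+a}$ are positive multiples of

$$\int_0^\infty\mathbb Ee^{-qZ}\frac{dq}{q^{a}},\qquad\int_0^\infty(1-\mathbb Ee^{-qZ})\frac{dq}{q^{1+a}},\qquad\int_0^\infty(\mathbb Ee^{-qZ}-1+q)\frac{dq}{q^{2+a}}.$$

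All integrands are nonnegative, and $1-\mathbb Ee^{-qZ}\le\min(1,q)$. Fatou's lemma completes the proof. □

For $2\gamma>\varepsilon$ and a number $\varrho\ge0$, consider

$$\tilde\phi(q)=\frac\varrho\gamma+\int_0^q(1+v)^{-\gamma}dv,\qquad \tilde W=\frac{\tilde\phi^2}2,\tag{2.5}$$

and the corresponding rate of change of $\log\chi$,

$$\Theta(\gamma,\varrho)=\mathcal D_1\tilde W(0)-\frac2\gamma\,\mathcal D_2\tilde W(0)+\frac1{\gamma(\gamma+1)}\,\mathcal D_3\tilde W(0).\tag{2.6}$$

The value of $\mathcal D_k(1+q)^{-\lambda}$ at zero is $\Gamma(\lambda+k+a)/\Gamma(\lambda)$. This is clear for $\lambda>0$ and extends analytically to $\lambda>-k-a$. With $\lambda=\gamma-1\ne0$ and $G(x)=\Gamma(x+1+a)/\Gamma(x+1)$, it follows that

$$\gamma(\gamma+1)\,\Theta(\gamma,\varrho)=\frac{(\lambda+a)(\lambda-\varepsilon)G(2\lambda)+a\varepsilon G(\lambda)}{\lambda}+\frac\varrho\gamma\,a\varepsilon\,G(\lambda).\tag{2.7}$$

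Define

$$H_a=\frac{G'(0)}{G(0)}=\sum_{j\ge1}\Big(\frac1j-\frac1{j+a}\Big),\qquad \kappa_a=a-\frac{H_a}{1+aH_a}.\tag{2.8}$$

**LEMMA 2.2.** (i) *Let $2/3\le a<1$. Then $0<\kappa_a<a-1/2$, and*

$$(r_1-2r_2+r_3)(Y_\gamma)>0\quad\forall\,\gamma\in(1,\infty],\qquad \lim_{\gamma\downarrow1}\frac{r_2(Y_\gamma)}{r_1(Y_\gamma)}=1+\frac1{a-\kappa_a}.$$

(ii) *We have $\Theta(1/2,1)=0$. If $a$ is close enough to 1, then $\Theta(\gamma,1)\le0$ for all $\gamma\in[1/3,1/2]$.*

PROOF. (i) Since $H_a\le1$, we have $\kappa_a\ge a-1/(1+a)>0$. The upper bound is equivalent to $H_a>1/(2-a)$. Here the left side is concave, the right side is convex, and they agree at $a=1$. So it suffices to note that

$$H_{2/3}=\tfrac32+\tfrac{\pi}{2\sqrt3}-\tfrac32\log3=0.758\ldots>\tfrac34.$$

For $\gamma=\infty$ we have $r_k=2^{k+a-1}-1$, and the second difference is $2^a$. For finite $\gamma$ the second difference is a positive multiple of $\Theta(\gamma,0)$. By (2.7) it is positive if $\lambda\ge\varepsilon$. If $0<\lambda<\varepsilon$, concavity of $\log G$ gives

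$$\Big(1+\frac\lambda a\Big)\Big(1-\frac\lambda\varepsilon\Big)\frac{G(2\lambda)}{G(\lambda)}\le e^{\lambda(1/a-1/\varepsilon+H_a)}\le e^{-\lambda/2}<1,$$

and positivity follows again. The computation leading to (2.7) also gives

$$\frac{r_2(Y_\gamma)}{r_1(Y_\gamma)}=\frac1\gamma\Big[2\lambda+1+a+\frac{\lambda G(\lambda)}{G(2\lambda)-G(\lambda)}\Big]\longrightarrow1+a+\frac1{H_a}.$$

(ii) Formula (2.7) can be rewritten as

$$\gamma(\gamma+1)\Theta(\gamma,1)=\frac{1-2\gamma}{1-\gamma}\Big[a\varepsilon\frac{\Gamma(\gamma+a)}{\Gamma(\gamma+1)}-(\gamma-\varepsilon)(1-\gamma+\varepsilon)\frac{\Gamma(2\gamma-\varepsilon)}{\Gamma(2\gamma)}\Big].$$

As $a\to1$, the bracket tends to $-\gamma(1-\gamma)$ uniformly on $[1/3,1/2]$. □

## 3. Failure of the classical exponents

In this section $2/3\le a<1$.

### 3.1. Bounds near the gelation point

We start from a bound on the typical particle size.

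**THEOREM 3.1.** *Let $\mu$ be a regular solution on $[0,T)$ with $m_{1+a}(t)\to\infty$ as $t\uparrow T$. Then, for every $\kappa\in(\kappa_a,a)$,*

$$s(t):=\frac{m_{2+a}(t)}{m_{1+a}(t)}\le C\,m_{1+a}(t)^{1/(a-\kappa)},\qquad0\le t<T.\tag{3.1}$$

We postpone its proof and first deduce the main result. A *global solution* is a family $\mu(t)$, $t\ge0$, with $m_0+m_1$ bounded, that satisfies the integrated form of (1.1) for all bounded measurable $f$. For existence see [16].

**THEOREM 3.2.** *Let $\mu$ be a global solution such that $\mu(0)\ne0$ has finite moments of all orders $r\ge0$. Then $0<t_{\rm gel}<\infty$. For every $\kappa\in(\kappa_a,2a-1)$ and $\sigma=2a-1-\kappa$,*

$$m_2(t)\le C(t_{\rm gel}-t)^{-(1-\kappa)/\sigma},\qquad s(t)\le C(t_{\rm gel}-t)^{-1/\sigma},\qquad t<t_{\rm gel},\tag{3.2}$$

$$m_1(0)-m_1(t)\ge c\,(t-t_{\rm gel})^{\kappa/\sigma},\qquad t_{\rm gel}\le t\le t_{\rm gel}+1,\tag{3.3}$$

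$$\limsup_{R\to\infty}R^\kappa\Big[m_1(0)-\int_{(0,R]}x\,\mu(t_{\rm gel},dx)\Big]=\infty.\tag{3.4}$$

**REMARK 3.3.** By Lemma 2.2 we may choose $\kappa<a-1/2$. Each of (3.2)–(3.4) then contradicts the corresponding classical prediction by a power. In particular, $\kappa/\sigma<1$.

PROOF OF THEOREM 3.2. By [16, Theorem 2.1] there is a maximal $T>0$ such that $m_2$ is locally integrable on $[0,T)$. Mass is conserved on this interval, and $T-t\ge(\int(1+x)^2\mu(t,dx))^{-1}$. If $f$ is the function $x^r$, $r\geq2$, continued linearly beyond some point, then $K\Delta f\le Cy^{2a}f(x)$ for $y\le x$. Gronwall's lemma shows that all moments are locally bounded, so $\mu$ is a regular solution on $[0,T)$.

*Step 1.* We adapt the gelation estimate of [7, 8]. Let $g(t)=m_1(0)-m_1(t)$, and let $\ell(z)$ be the multiple of $\int_0^z(1-e^{-v})v^{a-2}dv$ with $\ell(\infty)=1$. Thus $\ell(z)\asymp\min(z^a,1)$. Put

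$$F(t,p)=g(t)+\int x\,\ell(px)\,\mu(t,dx)=g(t)+C\int_0^p\phi(t,q)\,q^{a-2}dq.$$

Equivalently,

$$F(t,p)=\int_0^\infty\Big[m_1(0)-\int_{(0,z/p]}x\,\mu(t,dx)\Big]\ell'(z)\,dz.\tag{3.5}$$

The bracket is nondecreasing in $t$, and so are $F$ and $g$. For $q\le p$, the test function $1-e^{-qx}$ gives

$$\frac12\int_0^t\phi(t',q)^2dt'\le q\,g(t)+\int(e^{-qx}-1+qx)\,\mu(t,dx)\le CqF(t,p).$$

By Minkowski's inequality, $\int_0^t(F-g)^2dt'\le Cp^{2a-1}F(t,p)$. We claim that

$$F(t_0,p)\le2g(t_0+h)+Cp^{2a-1}/h\qquad\forall\,t_0\ge0,\ h,p>0.\tag{3.6}$$

Indeed, suppose $F(t_0,p)>2g(t_0+h)$. On $[t_0,t_0+h]$ the function $I(t)=\int_{t_0}^tF^2dt'$ then satisfies $I\le D\sqrt{I'}$ with $D=Cp^{2a-1}$. Integration over the second half of the interval gives $I(t_0+h/2)\le2D^2/h$. Since $I(t_0+h/2)\ge hF(t_0,p)^2/2$, the claim follows.

*Step 2.* If $T=\infty$, then $g=0$ and (3.6) gives $F(0,p)=0$, which is false. Hence $T<\infty$ and $m_2\to\infty$. Since $\dot m_2=m_{1+a}^2$ and $m_{1+a}$ is nondecreasing, Theorem 3.1 applies. By (2.3) at $p=0$ and (3.1),

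$$\dot m_{1+a}\ge c\,m_{1+a}^2\,s^{-\varepsilon}\ge c\,m_{1+a}^{1+\sigma/(a-\kappa)}.$$

Thus $m_{1+a}\le C(T-t)^{-(a-\kappa)/\sigma}$. Together with (3.1) and $m_2\le m_{1+a}s^\varepsilon$, this gives (3.2) with $T$ in place of $t_{\rm gel}$.

*Step 3.* For small $p$, the ratio $N_1(t,p)/m_{1+a}(t)$ exceeds $1/2$ at $t=0$. It tends to zero as $t\uparrow T$, because $N_1(t,p)\le Cp^{-a}m_1(0)$. At a time $t$ where it equals $1/2$, Jensen's inequality gives $ps(t)\ge\log2$. Therefore

$$F(T,p)\ge F(t,p)\ge c\,p^aN_1(t,p)\ge c\,p^as(t)^{a-\kappa}\ge c\,p^\kappa.\tag{3.7}$$

Apply (3.6) with $t_0=T$ and with $p^\sigma$ a small multiple of $h$. This gives $g(T+h)\ge ch^{\kappa/\sigma}$ for $h\le1$. Hence $T=t_{\rm gel}$, and (3.3) holds.

If (3.4) failed, then (3.5) would give $F(T,p)\le Cp^\kappa$. This contradicts (3.7) for a smaller value of $\kappa$. □

### 3.2. A minimum principle

Theorem 3.1 rests on a lower bound for $\chi$ that improves as $N_1$ grows.

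**LEMMA 3.4.** *For every $\chi_1\in(1,2)$ there is $\eta\in(0,1)$ such that every regular solution satisfies*

$$\frac1{\chi(t,p)}<\frac1{\chi_1}+\Big(\frac{m_{1+a}(0)}{N_1(t,p)}\Big)^\eta\qquad\forall\,t<T,\ p\ge0.\tag{3.8}$$

PROOF. Choose $\eta$ so small that

$$\big((1-\eta)r_1-2r_2+r_3\big)(Y)>0\tag{3.9}$$

for every $Y>0$ with mean 1 and Laplace transform $L$ such that

$$\mathbb EY^2\le\chi_1,\qquad LL''/(L')^2\ge L^\eta\,\mathbb EY^2.\tag{3.10}$$

This is possible. Otherwise there are counterexamples $Y_n$ with $\eta_n\to0$ and $\mathbb EY_n^2\to1+1/\gamma$ for some $\gamma\in(1,\infty]$. Since $L_n(q)\ge e^{-q}$, Lemma 2.1 applies and contradicts Lemma 2.2(i).

Put $y_0=m_{1+a}(0)$, $h(y)=y/\chi_1+y_0^\eta y^{1-\eta}$, and

$$\Psi(N)=N_3-N_2^2/h(N_1),\qquad N=(N_1,N_2,N_3).$$

The function $\Psi$ is concave, because $h$ is positive and concave. Inequality (3.8) says that $\Psi(N(t,p))>0$.

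This holds whenever $N_1\le y_0$. In particular it holds at $t=0$. Since $N_1\le Cp^{-\varepsilon}m_{2a}$, it also holds for large $p$, locally uniformly in $t$. If (3.8) fails, there is thus a point $(t_0,p_0)$ with $t_0>0$ at which $\Psi(N)=0$ and $\partial_t\Psi(N)\le0$, while $\Psi(N(t_0,\cdot))\ge0$. We insert the two terms of (2.3) into $\partial_t\Psi(N)=\nabla\Psi\cdot\dot N$.

Since $N_{k+a}=\mathcal D_0N_k$, the second term contributes

$$\frac{\phi(p_0)}{|\Gamma(-a)|}\int_0^\infty\nabla\Psi(N(p_0))\cdot\big[N(p_0+q)-N(p_0)\big]\frac{dq}{q^{1+a}}.$$

By concavity, the scalar product is at least $\Psi(N(p_0+q))\ge0$.

The first term contributes

$$\Lambda N_3\,(\vartheta r_1-2r_2+r_3)(Y^{(p_0)}),\qquad\vartheta=N_1h'(N_1)/h(N_1)\ge1-\eta.$$

At time $t_0$ we have $\chi\ge N_1/h(N_1)$, with equality at $p_0$. Moreover, $h(Ly)\le L^{1-\eta}h(y)$ for $L\le1$. Hence $Y^{(p_0)}$ satisfies (3.10), and this contribution is positive by (3.9). This contradicts $\partial_t\Psi(N)\le0$. □

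PROOF OF THEOREM 3.1. Let $Y(t)$ be the variable $Y^{(0)}$ at time $t$. Its Laplace transform $L$ satisfies

$$\frac{LL''}{(L')^2}(q)=\chi(t,q/s),\qquad N_1(t,q/s)=m_{1+a}L(q)\ge m_{1+a}e^{-q}.$$

By Lemma 3.4, the hypothesis of Lemma 2.1 holds as $t\uparrow T$, for every $\gamma>1$. Letting $\gamma\downarrow1$, we obtain from (2.3) and Lemma 2.2(i) that

$$\limsup_{t\uparrow T}\frac{\dot m_{2+a}/m_{2+a}}{\dot m_{1+a}/m_{1+a}}=\limsup_{t\uparrow T}\frac{r_2(Y(t))}{r_1(Y(t))}\le1+\frac1{a-\kappa_a}.$$

Integration gives (3.1). □

### 3.3. Comments

The estimates in [7] that agree with the classical power law are integrated in time. They do not conflict with (3.4), which concerns the single time $t_{\rm gel}$. The constant $\kappa_a$ was chosen for its simple form, and we do not claim that it is sharp.

## 4. Self-similar gelation

A *profile with exponent* $\kappa\in(0,2a-1)$ is a regular measure $\Phi$ such that, for all admissible $f$,

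$$\int\big[xf'(x)-(1+\kappa)f(x)\big]\Phi(dx)=\frac12\iint\Delta f\,K\,\Phi(dx)\Phi(dy).\tag{4.1}$$

With $s=(\sigma(T-t))^{-1/\sigma}$, formula (1.2) then defines a regular solution, whose moments are proportional to $s^{r-1-\kappa}$.

**THEOREM 4.1.** *There is $a_*\in(1/2,2/3)$ such that the following holds.*

(i) *For every $a\in(a_*,1)$ there is a profile with $0<\kappa<a-1/2$. It has a positive continuous density, and for some $A,\delta>0$,*

$$\lim_{x\to0}x^{2+\kappa}\Phi(x)=A,\qquad\int_1^\infty e^{\delta x}\Phi(x)\,dx<\infty.\tag{4.2}$$

(ii) *For $a=a_*$ there is a profile with $\kappa=a-1/2$.*

(iii) *For $2/3\le a<1$, every profile has $\kappa\le\kappa_a$.*

Part (iii) follows by applying Theorem 3.1 to the self-similar solution. For (i) and (ii) we follow a branch of profiles starting from $a=1$. As in global bifurcation theory, the branch is controlled by a sign pattern that persists along it.

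### 4.1. A distributional equation

Put $\nu=\kappa+\varepsilon$, so that $\kappa<a-1/2$ means $\nu<1/2$. Given $Y>0$, let

$$S=Y+VY',$$

and let $\hat S$ have the law proportional to $x^{-\varepsilon}\,\mathbb P(S\in dx)$. Let $B$ be independent of $\hat S$, with law

$$\Big(1-\frac\kappa a\Big)\big[\delta_1(db)+\kappa\,b^{-\nu}\mathbb 1_{(0,1)}(b)\,db\big],\qquad \mathbb EB^r=\frac{(a-\kappa)(a+r)}{a(a+r-\kappa)}\quad(r>\nu-1).$$

A *fixed point* is a triple $(a,\kappa,Y)$ with $a<1$, $0<\kappa<2a-1$, $\mathbb EY=1$ and $\mathbb EY^{-u}<\infty$ for some $u>\varepsilon$, such that

$$Y\overset{d}{=}B\hat S.\tag{4.3}$$

We associate with it the measure

$$\Phi(dx)=m\,x^{-1-a}\,\mathbb P(Y\in dx),\qquad m=\frac{a-\kappa}{a\,\mathbb ES^{-\varepsilon}}.$$

The functions $\phi,N_k,W,\chi,\varrho$ below refer to this measure. Since $S^2\ge VYY'$,

$$\mathbb ES^{-2u}\le(\mathbb EY^{-u})^2/(1-u),\qquad0<u<1.\tag{4.4}$$

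**LEMMA 4.2.** *For every fixed point, $\Phi$ is a profile, and*

$$\lim_{p\to\infty}\varrho(p)=\frac{1-\nu}\nu,\qquad\lim_{p\to\infty}\chi(p)=\frac{2-\nu}{1-\nu}.\tag{4.5}$$

*The convergence is uniform along any sequence of fixed points such that $(a_n,\kappa_n)\to(a,\kappa)$ with $a\le1$, $0<\kappa<2a-1$, and $\mathbb EY_n^{-u}$ is bounded for some $u>1-a$. If $\nu<1/2$, then $\Phi$ has a positive continuous density satisfying (4.2).*

PROOF. By (4.3), a finite moment of $Y$ of order $r\geq1$ gives one of order $r+\varepsilon$. So $\Phi$ is regular. The variable $S$ has a density $f_S$, and (4.3) reads

$$x^2\Phi(x)=m^2f_S(x)+\kappa m^2x^{-\kappa}\,\mathbb E[S^{\kappa-1};S>x].\tag{4.6}$$

Since $xf'-(1+\kappa)f=x^{2+\kappa}(x^{-1-\kappa}f)'$, the left side of (4.1) equals $m^2\,\mathbb E\,(f/x)'(S)$. Averaging over $V$ and symmetrizing turns this into $m^2\,\mathbb E[\Delta f(Y,Y')/(2YY')]$, which is the right side.

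By (4.3) and (4.4), a bound on $\mathbb EY^{-u}$ gives one on $\mathbb EY^{-u'}$ whenever $u'\le2u-\varepsilon$ and $u'<1-\nu$. Iteration bounds $\mathbb EY^{-u}$ for every $u\in(0,1-\nu)$. As $2(1-\nu)=1-\kappa+\sigma$, we get $\mathbb ES^{\kappa-1-\delta}\le C$ for some $\delta>0$. Inserting (4.6) into the definition of $N_k$ now gives

$$N_k(p)=A\,\Gamma(k-\nu)\,p^{\nu-k}\big(1+O(p^{-\delta})\big),\qquad A=\kappa m^2\,\mathbb ES^{\kappa-1},\qquad k=1,2,3.$$

This implies (4.5). All constants are uniform along the sequences described.

Let $\nu<1/2$ and $u\in(1/2,1-\nu)$. The density of $VY'$ is $g(z)=\mathbb E[Y^{-1};Y>z]\le\min(Cz^{u-1},z^{-1})$, so $g\in L^2$. Hence

$$\|f_S\|_{L^2(0,x)}\le\mathbb P(Y\le x)\,\|g\|_{L^2}\le Cx^u.$$

Since $u>\varepsilon$ and $\nu<1/2$, (4.6) shows that the density $f_Y$ is square integrable on bounded intervals. So $f_S=f_Y*g$ is continuous on $[0,\infty)$. By (4.3), the essential supremum of $Y$ is twice itself, so $S$ is unbounded. Continuity, positivity and the limit in (4.2) now follow from (4.6).

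Finally, for integers $k\geq2$ the moments of $\Phi$ satisfy

$$(k-1-\kappa)\,m_k=\frac12\sum_{j=1}^{k-1}\binom kj m_{j+a}m_{k-j+a}.\tag{4.7}$$

Write $m_k=b_k\,k!\,k^{-3}D^{k-2}$ and use $m_{j+a}\le m_j^\varepsilon m_{j+1}^a$ for $j\ge2$. For $k\ge3$ this gives

$$b_k\le CD^{-\varepsilon}b_{k-1}^\varepsilon b_k^a+CD^{-2\varepsilon}\max_{2\le j<k}b_j^2,$$

with $C$ independent of $k$ and $D$. For large $D$, induction yields $b_k\le b_2$, and the exponential moment follows. □

### 4.2. A maximum principle

A fixed point is called *simple* if $\nu<1/2$ and there is $p_1>0$ such that

$$W''\ge0\ \text{ on }[0,p_1],\qquad W''\le0\ \text{ on }[p_1,\infty),\tag{4.8}$$

and $\chi\le3$ on $[0,p_1]$.

For a simple fixed point, the Laplace transform $L=N_1/m$ of $Y$ satisfies $L\le(1+2p)^{-1/2}$ on $[0,p_1]$, by (2.2). Hence $W'\le m^2$ there, and by (4.8) everywhere. Since $W'\ge m^2pL^2$, we obtain the uniform bounds

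$$\mathbb EY^2\le3,\qquad L(p)\le p^{-1/2},\qquad\mathbb EY^{-u}\le C_u\quad(0<u<\tfrac12).\tag{4.9}$$

**LEMMA 4.3.** *Consider a fixed point with $\nu<1/2$.*

(a) *If $W''(p)=0$ and $W''\le0$ on $[p,\infty)$, then $\dot N_1(p)<0$, $\chi(p)<3$ and $W'''(p)<0$.*

(b) *If (4.8) holds and $\max_{[0,p_1]}\chi=1+1/\gamma$ with $\gamma\in[1/3,1/2]$, then $\Theta(\gamma,1)>0$.*

PROOF. By (4.5), $W''<0$ near infinity. Equation (4.1) gives

$$\dot N_k=(k-\nu)N_k-pN_{k+1}.\tag{4.10}$$

(a) The Taylor remainders of $W$ at $p$ of orders 1 and 2 coincide. They are nonpositive and not identically zero, so (2.4) gives $\dot N_1<0<\dot N_2$. By (4.10),

$$\chi=\frac{pN_3/N_2}{pN_2/N_1}<\frac{2-\nu}{1-\nu}<3.$$

Since $\varrho(p)=1$, (2.2) gives $W'''(p)<0$.

(b) By (a), the maximum is attained at some $p_2\in[0,p_1)$. At this point, (4.10) gives

$$\frac{\dot N_1}{N_1}-2\frac{\dot N_2}{N_2}+\frac{\dot N_3}{N_3}=\frac{p\chi'}{\chi}=0.\tag{4.11}$$

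Choose $c_1,c_2>0$ so that $\hat\phi(q)=c_1\phi(p_2+c_2q)$ has $\hat\phi'(0)=1$ and $\hat\phi''(0)=-\gamma$, and put $\hat W=\hat\phi^2/2$. Then $\hat\phi$ agrees to third order at zero with the function $\tilde\phi$ of (2.5), where $\varrho=\varrho(p_2)\le1$.

On the interval corresponding to $[p_2,p_1]$, the bound $\chi\le1+1/\gamma$ and (2.2) give $\hat\phi'\le\tilde\phi'$. So $\hat W\le\tilde W$ and $\hat W'\le\tilde W'$ there. Beyond this interval $\hat W$ is concave. The function $\tilde W$ is convex, because

$$\frac{\tilde\phi\,|\tilde\phi''|}{(\tilde\phi')^2}=\frac\gamma{1-\gamma}+\Big(\varrho-\frac\gamma{1-\gamma}\Big)(1+q)^{\gamma-1}\le1.$$

Hence $\hat W\le\tilde W$ everywhere, with strict inequality for large $q$.

The signs in (2.6) match those of the prefactors of $\mathcal D_1,\mathcal D_2,\mathcal D_3$. Replacing $\tilde W$ by $\hat W$ therefore strictly decreases (2.6). The resulting value is zero, by (2.4) and (4.11). Thus $0<\Theta(\gamma,\varrho)\le\Theta(\gamma,1)$. □

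The next two lemmas treat the ends of the parameter interval.

**LEMMA 4.4.** *Let $(a_n,\kappa_n,Y_n)$ be fixed points with $a_n\to1$, $\kappa_n\to1/2$ and $Y_n\to Y_{1/2}$ in law. Assume that $\limsup\mathbb EY_n^2\le3$ and that $\mathbb EY_n^{-u}$ is bounded for some $u>0$. Then they are simple for large $n$.*

PROOF. We drop the index $n$. By Theorem 4.1(iii), $\nu<1/2$. The functions $N_1,N_2,N_3$ converge uniformly to those of $\phi=(\sqrt{1+2p}-1)/2$, for which $\chi=3$ and $\varrho<1$. Also $N_a(2)\to1/(2\sqrt5)$. Together with Lemma 4.2, this gives, for large $n$,

$$\chi\le4\ \text{ on }[0,\infty),\qquad W''>0\ \text{ on }[0,2],\qquad N_a(2)<\tfrac14.$$

Let $p_1>2$ be the largest zero of $W''$. It suffices to prove $W''>0$ on $(2,p_1)$, since Lemmas 4.3(b) and 2.2(ii) then give $\chi<3$ on $[0,p_1]$.

Put $\alpha=pN_1/\phi$, $\beta=pN_2/N_1$ and $\xi=\dot N_1/N_1$. Then

$$p\alpha'=\alpha(1-\alpha-\beta),\qquad\beta=1-\nu-\xi,\qquad W''=N_1^2\,\frac{\alpha-\beta}\alpha.$$

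By Lemma 4.3(a), $\alpha(p_1)=\beta(p_1)>1/2$, and $W''>0$ immediately to the left of $p_1$. Let $p_0\ge2$ be minimal such that $\alpha>\beta$ and $\alpha+\beta>1$ on $(p_0,p_1)$. On this interval $\alpha$ decreases. Suppose $p_0>2$.

The integral formula in (2.4) gives $\dot N_1(p_0)\ge\dot N_1(p_1)$. Since $\dot N_1(p_1)<0$ and $N_1$ decreases, $\xi(p_0)\ge\xi(p_1)$. Therefore $\beta(p_0)\le\beta(p_1)<\alpha(p_0)$.

Minimality of $p_0$ now forces $\alpha(p_0)+\beta(p_0)=1$, that is, $\xi(p_0)=\alpha(p_0)-\nu>0$. Let $\bar\xi=\xi(p_3)$ be the maximum of $\xi$ on $[p_0,p_1]$. On this interval,

$$\alpha-\beta<(\alpha-\nu)+\xi\le2\bar\xi,\qquad\alpha>\tfrac12.$$

So $W''\le4\bar\xi N_1^2$ on $[p_0,\infty)$, and (2.4) yields

$$\bar\xi\le\frac{4\bar\xi}{\Gamma(\varepsilon)}\int_{p_3}^\infty N_1(q)(q-p_3)^{-a}dq=4\bar\xi\,N_a(p_3)<\bar\xi.$$

This contradiction shows that $p_0=2$. □

**LEMMA 4.5.** *There is no simple fixed point with $a$ sufficiently close to $1/2$.*

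PROOF. Otherwise take a sequence of them with $a\to1/2$, so that $\kappa\to0$ and $B\to1$ in law. By (4.9) and (4.4), a subsequence converges to a solution of $Y\overset d=\hat S$ with $\varepsilon=1/2$. In the limit,

$$\phi'(p)=m^2\,\mathbb E[S^{-1/2}e^{-pS}]=\frac1{\sqrt\pi}\int_p^\infty\frac{W'(q)}{q\sqrt{q-p}}\,dq.$$

The function $W'$ is bounded, and it is either nondecreasing or eventually nonincreasing.

Regard $J=2\pi W'$, $y=2\sqrt{\pi p}\,\phi'$ and $z=\sqrt{\pi/p}\,\phi$ as functions of $x=\log p$. Then

$$J=yz,\qquad y(x)=\mathbb EJ(x+X_1),\qquad z(x)=\mathbb Ey(x-X_2).$$

Here $e^{-X_1}$ has the arcsine law, so that $\mathbb EX_1=2\log2$, and $X_2$ is an independent exponential variable with mean 2.

The three functions have a common limit at $+\infty$, which is 0 or 1. If $J$ is nondecreasing, the limit is 1 and $J,y,z\le1$. If $J$ is eventually nonincreasing, then eventually $y\le J$ and thus $z\ge1$. So the limit is again 1, and eventually $J,y,z\ge1$. In both cases $v=|J-1|$ is eventually positive, because $J$ is analytic and nonconstant.

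Now $J-1=z(y-1)+(z-1)$, and $z(x)-1$ is the sum of $e^{-M/2}(z(x-M)-1)$ and $\mathbb E[y(x-X_2)-1;X_2\le M]$. For fixed $M$ and large $x$ all these terms have the same sign. Hence

$$v(x)\ge z(x)\,\mathbb Ev(x+X_1)+\mathbb E[v(x+X_1-X_2);X_2\le M].$$

Condition $X_1$ and $X_2$ to be at most $M$, and put $X=X_1-IX_2$, where the independent Bernoulli variable $I$ is chosen so that $\mathbb EX=0$. Its parameter tends to $\log2<1$ as $M\to\infty$. For large $M$ there are therefore $\theta>1$ and $x_0$ such that

$$v(x)\ge\theta\,\mathbb Ev(x+X)>0\qquad\forall\,x\ge x_0.$$

By Donsker's theorem, a centered random walk with bounded steps, started in the middle of a sufficiently long interval, stays in it for $n$ steps with probability at least $c\,\theta^{-n/2}$. Iterating the last inequality on such an interval in $[x_0,\infty)$ gives $v\ge c\,\theta^{n/2}$ at its midpoint for all $n$. This is impossible. □

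### 4.3. Continuation in the exponent

We use the continuation theorem of Leray–Schauder and Browder [3, 13]. If $\mathcal K$ is a nonempty compact convex subset of a Banach space and $\mathcal T:[a_1,1]\times\mathcal K\to\mathcal K$ is continuous, then $\mathcal F=\{(a,P):\mathcal T(a,P)=P\}$ has a connected subset $\mathcal C$ that meets both $\{a=a_1\}$ and $\{a=1\}$.

PROOF OF THEOREM 4.1(i) AND (ii). *Step 1: the map.* By Lemma 4.5, fix $a_1\in(1/2,2/3)$ at which there is no simple fixed point. Choose

$$1-a_1<u<u_1<u_2<\tfrac12,\qquad u_1+1-a_1<2u.$$

Let $R_0\ge3$ bound $\mathbb EY^{-u}$ whenever $L(p)\le p^{-1/2}$, and put $R=R_0+8$. Let $\mathcal K$ be the set of laws on $(0,\infty)$ with $\mathbb EY=1$, $\mathbb EY^2\le R$ and $\mathbb EY^{-u}\le R$. The Laplace transform identifies $\mathcal K$, with the weak topology, with a compact convex subset of $C_0[0,\infty)$.

Given $a\in[a_1,1]$ and $Y$ with law $P\in\mathcal K$, let $\kappa\in[0,a-u_2]$ minimize $|\mathbb E(B\hat S)-1|$. Put $\hat Y=B\hat S/\mathbb E(B\hat S)$. Since $\mathbb EB$ is strictly decreasing in $\kappa$, the bound (4.4) shows that $\kappa$ and the law $\hat P$ of $\hat Y$ depend continuously on $(a,P)$. Moreover, $\mathbb E\hat Y^{-u_1}$ and $\mathbb E\hat Y^{2+\varepsilon}$ are bounded.

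As $a\to1$ we have, uniformly on $\mathcal K$, $\mathbb E\hat S\to3/2$, $\kappa\to1/2$ and $\mathbb EB^2\to3/5$. Hence

$$\mathbb E\hat Y^2\le\tfrac45\,\mathbb EY^2+\tfrac35+o(1),\tag{4.12}$$

which is less than $R-1$ for $a$ near 1. It follows that $v=\max(\mathbb E\hat Y^{-u},\mathbb E\hat Y^2,R-1)$ is continuous on $[a_1,1]\times\mathcal K$. Let $P_*$ be the law of $Y_{1/2}$, and define the continuous map

$$\mathcal T(a,P)=\vartheta\hat P+(1-\vartheta)P_*\in\mathcal K,\qquad\vartheta=\min\Big(1,\frac{R-R_0}{v-R_0}\Big).$$

At $a=1$ the law $P_*$ solves (4.3). Indeed, $L=(1+2p)^{-1/2}$ gives $\mathbb Ee^{-pS}=(1-L)/p$ and $\mathbb Ee^{-pBS}=(L^{-1}-L)/(2p)=L$. At $a=1$ the map $P\mapsto\hat P$ also contracts the distance $\sup_p|L-\tilde L|/p^2$ by the factor $\frac35\cdot\frac43<1$ (cf. [4]). So $(1,P_*)$ is the only point of $\mathcal F$ with $a=1$.

The conditions $v<R$ and $0<\kappa<a-u_2$ define an open subset of $\mathcal F$ that contains $(1,P_*)$. Its points with $a<1$ are fixed points in the sense of (4.3). By (4.9), it contains all simple fixed points with $a\ge a_1$. Let $\Sigma$ consist of these simple fixed points and $(1,P_*)$.

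*Step 2: $\Sigma$ is open in $\mathcal F$.* At $(1,P_*)$ this follows from (4.12) and Lemma 4.4.

At any other point of $\Sigma$, Lemma 4.3(a) gives $W''<0$ on $(p_1,\infty)$. Lemma 4.3(b) and $\Theta(1/2,1)=0$ give $\chi<3$ on $[0,p_1]$. So for some $p_2>p_1$,

$$\nu<\tfrac12,\qquad\chi<3\ \text{ on }[0,p_2],\qquad W''<0\ \text{ on }[p_2,\infty).$$

These properties persist at nearby points of $\mathcal F$, by uniform convergence of $N_1,N_2,N_3$ and by Lemma 4.2. By (2.2), they imply $W'''<0$ at every zero of $W''$. Hence $W''$ has exactly one zero, and the nearby points are simple.

*Step 3: the boundary of $\Sigma$.* A point of $\bar\Sigma$ with $a<1$ satisfies (4.3) with $0\le\kappa\le a-1/2$. Suppose $\kappa=0$, so that $Y\overset d=\hat S$. With $x_0=\operatorname{ess\,inf}Y$, we get

$$\mathbb P(Y\le x_0+h)\le C\,\mathbb P(Y\le x_0+h)\;\mathbb E[(VY')^{-\varepsilon};VY'\le h].$$

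This is false for small $h>0$. So $\kappa>0$, and the point is a fixed point.

If $\kappa<a-1/2$, then by Lemma 4.2 the values $p_1$ of the approximating points stay bounded, and the limit is simple. Thus the compact set $\bar\Sigma\setminus\Sigma$ consists of fixed points with $\kappa=a-1/2$. By part (iii), they have $a<2/3$.

*Step 4.* The connected set $\mathcal C$ meets $\Sigma$ at $a=1$ and the complement of $\Sigma$ at $a=a_1$. Hence $\bar\Sigma\setminus\Sigma\ne\emptyset$. Let $a_*$ be the largest value of $a$ on this set. This proves (ii).

Suppose that $\Sigma$ had no point with $a=a'$, for some $a'\in(a_*,1)$. Then $\Sigma\cap\{a>a'\}$ would be open and closed in $\mathcal F$. It would contain $\mathcal C$, which is impossible. Now (i) follows from Lemma 4.2. □

## 5. Convergence to the self-similar form

For a regular measure $\mu$, let $\bar s=m_3/m_2$ and define the normalized measure $\bar\mu$ by

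$$\langle f,\bar\mu\rangle=\frac{\bar s^2}{m_2}\int f(x/\bar s)\,\mu(dx).$$

Its moments $M_r$ satisfy $M_2=M_3=1$. In this section $\Phi$ is the profile of a simple fixed point, and $\kappa$ is its exponent.

**THEOREM 5.1.** *For every $R\ge4$ there is $a_R<1$ with the following property. Let $a_R<a<1$, and let $\mu$ be as in Theorem 3.2, with*

$$m_1m_3\le Rm_2^2,\qquad m_2m_4\le Rm_3^2\qquad\text{at }t=0.$$

*Then, as $t\uparrow t_{\rm gel}$, the probability measures $x^2\bar\mu(t,dx)$ converge weakly to $x^2\bar\Phi(dx)$. For some $c_1,c_2>0$,*

$$\bar s(t)\sim c_1(t_{\rm gel}-t)^{-1/\sigma},\qquad m_2(t)\sim c_2(t_{\rm gel}-t)^{-(1-\kappa)/\sigma}.$$

*Moreover, $\kappa=\frac12-\frac32\varepsilon+o(\varepsilon)$ as $a\to1$.*

The monodisperse state satisfies the assumptions. The proof perturbs a contraction for the solvable kernel, as was done in [5] for the constant kernel. It uses a weighted norm of a primitive, in the spirit of [9]. An expansion of the exponent in $\varepsilon$ was first carried out in [2].

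PROOF. In the time $d\tau=m_2\bar s^{-2\varepsilon}dt$, equation (1.1) becomes

$$\frac d{d\tau}\langle f,\bar\mu\rangle=\frac12\iint\Delta f\,K\,d\bar\mu\,d\bar\mu-\big\langle b\,(xf'-2f)+b_0f,\ \bar\mu\big\rangle,\tag{5.1}$$

where

$$b_0=\frac{d\log m_2}{d\tau}=M_{1+a}^2,\qquad b=\frac{d\log\bar s}{d\tau}=3M_{1+a}M_{2+a}-M_{1+a}^2.$$

The measure $\bar\Phi$ is stationary, with coefficients $b^*$ and $b_0^*=(1-\kappa)b^*$.

*Step 1: an invariant set.* Let $\eta=1/(16R)$, $r=2-\eta$ and $\varepsilon\le\eta/4$. Let $\mathcal B$ be the set of normalized measures with $M_4\le R$ and $M_r\le R'$, where $R'\geq R$ is chosen below. On $\mathcal B$, the moments are uniformly Lipschitz in their order on $[2-3\eta/4,3]$. So $b=2+O(\varepsilon)$ and $b_0=1+O(\varepsilon)$.

The Paley–Zygmund inequality gives $\int_{x\le1/2}x^2d\bar\mu\le1-4\eta$. Using $M_{3+a}\le M_4$, (2.1) and the Cauchy–Schwarz inequality, we get

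$$\frac{dM_4}{d\tau}\le3-M_4+O(\varepsilon)M_4,\qquad\frac{dM_r}{d\tau}\le\Big(\sqrt{(1-4\eta)M_r}+2\Big)^2-(1-2\eta)M_r+O(\varepsilon).$$

Choose $R'$ large and then $\varepsilon$ small. Then $\mathcal B$ is invariant, and it contains the initial state. Since $m_2\to\infty$, the time $\tau$ runs to infinity.

By (4.9), the moments of $\bar\Phi$ of orders in $[r,7/2]$ are bounded independently of $a$. So the first inequality also holds for $\bar\Phi$, where it gives $M_4\le4$. Thus we may assume $\bar\Phi\in\mathcal B$.

*Step 2: the norm.* Put $\pi=\bar\mu-\bar\Phi$ and $\omega(z)=1+\delta z^{r-4}$, with $\delta\in(0,1)$ to be chosen. Define

$$e_z(x)=\tfrac16\big[(x-z)_+^3-(x^3-3zx^2)\mathbb 1_{z<1}\big],\qquad D(z)=\langle e_z,\pi\rangle,\qquad\|\pi\|=\int_0^\infty\omega\,|D|\,dz.$$

The functions $e_z$ are nonnegative and convex, and $\|\pi\|\le C$. Since $\pi$ annihilates $x^2$ and $x^3$, Taylor's formula gives

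$$\langle g,\pi\rangle=\int_0^\infty g^{(4)}D\,dz\tag{5.2}$$

whenever $g(0)=g'(0)=0$ and $|g^{(4)}(x)|\le C(x^{r-4}+x)$. The choices $g=x^{1+a}$ and $g=x^{2+a}$ show that

$$|b-b^*|+|b_0-b_0^*|\le C_\delta\,\varepsilon\,\|\pi\|.\tag{5.3}$$

*Step 3: contraction.* At a fixed time, let $f=\int\omega(z)\operatorname{sgn}D(z)\,e_z\,dz$. Then $f^{(4)}=\omega\operatorname{sgn}D$, and $x^j|f^{(j)}|\le C(x^r+x^4)$ for $j\le4$.

Apply (5.1) to $e_z$ for both solutions, multiply the difference by $\omega\operatorname{sgn}D$, and integrate in $z$. All integrals converge absolutely on $\mathcal B$. Using $xe_z'=3e_z-z\partial_ze_z$, an integration by parts and (5.3), we obtain

$$\frac d{d\tau}\|\pi\|\le\int\big\langle x^a\Delta f(\cdot,y),\pi\big\rangle\,y^a\zeta(dy)-\int\big[5+(1-2\eta)\delta z^{r-4}\big]|D|\,dz+C_\delta\,\varepsilon\|\pi\|,$$

where $\zeta=(\bar\mu+\bar\Phi)/2$.

For fixed $y$, apply (5.2) and Leibniz's rule to $x^a\Delta f(x,y)$. The term with no derivative on $x^a$ is nonpositive, since

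$$\big[f^{(4)}(x+y)-f^{(4)}(x)\big]D(x)\le\big[\omega(x+y)-\omega(x)\big]|D(x)|\le0.$$

The terms with at least two derivatives on $x^a$ carry a factor $\varepsilon$. For $j\le2$,

$$x^j|\partial_x^j\Delta f|\le Cxy\big[(x+y)^2+x^{r-2+\varepsilon}y^{-\varepsilon}\big].$$

After integration in $y$, these terms therefore contribute at most $C_\delta\,\varepsilon\|\pi\|$.

In the remaining term, the coefficient of $|D(x)|$ is at most

$$4x^{-\varepsilon}\int\big[y+\delta x^{r-4}\min(x,y)\big]y^a\zeta(dy)\le4+C\delta x^{r-4}\min(x^{\eta/2},1)+C_\delta\,\varepsilon\,\omega(x).$$

Here we used $\min(x,y)\,y^a\le x^{\eta-\varepsilon}y^r$ for $x\le1$, and $x^{-\varepsilon}\le1+\varepsilon/x$. The constant $C$ does not depend on $\delta$.

Choose $\delta$ so that $\delta x^{r-4}\big(C\min(x^{\eta/2},1)-\frac14\big)\le\frac14$ for all $x$, and then take $\varepsilon$ small. It follows that $\frac d{d\tau}\|\pi\|\le-\frac12\|\pi\|$.

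*Step 4.* Weak convergence now follows from (5.2). By (5.3), $\bar s\,e^{-b^*\tau}$ and $m_2e^{-b_0^*\tau}$ have positive limits. Hence

$$t_{\rm gel}-t=\int_\tau^\infty\bar s^{2\varepsilon}m_2^{-1}\,d\tau'\sim c\,e^{-\sigma b^*\tau},$$

which gives the two power laws.

Finally, $Y\to Y_{1/2}$ in law as $a\to1$, because $\mathcal F$ is compact and has only one point with $a=1$. By (4.7) with $k=2,3$ and by (4.9),

$$\frac{2-\kappa}{3(1-\kappa)}=\frac{\mathbb EY^\varepsilon}{\mathbb EY^{1+\varepsilon}}=1-\varepsilon\,\mathbb E\big[(Y_{1/2}-1)\log Y_{1/2}\big]+o(\varepsilon)=1-2\varepsilon+o(\varepsilon).$$

Solving for $\kappa$ completes the proof. □

## 6. Concluding remarks

For $2/3\le a<1$, the power law of constant mass flux does not describe the gelation point of the kernel $(xy)^a$, for any initial distribution with finite moments. Theorem 4.1(ii) shows that some restriction on $a$ is necessary in Theorem 3.1, since at $a_*$ the bound (3.1) fails for every $\kappa<a-1/2$. The value $2/3$ is not claimed to be optimal.

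Several questions remain open. We have proved convergence only for $a$ near 1, with a threshold that depends on moment ratios of the initial state. Uniqueness and stability of the profile in the whole range of Theorem 4.1 are not established here, and neither is existence for $1/2<a<a_*$. Lemma 4.5 shows that close to $a=1/2$ a profile cannot have the shape used in our construction. The computations in [6] also indicate a change of behavior there.

It would also be of interest to transfer the anomalous exponents to finite particle systems. We expect them to govern both the size of the largest cluster at gelation in the direct simulation model and the fluctuations of the explosion time in the mass flow model of [17].
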